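\documentclass[a4paper,11pt]{article}

\usepackage{latexsym,amsfonts,amsmath,amssymb}

\title{\textsf{On the asymptotic completeness of the renormalized Nelson model with a generic dispersion relation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\h}{\mathfrak{H}}
\newcommand{\Hms}{\mathfrak{H}_{\mathrm{ms}}}
\newcommand{\Fock}{\mathfrak{F}}
\newcommand{\Vac}{\mathfrak{K}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\dG}{d\Gamma}
\newcommand{\Pf}{P_{\mathrm{f}}}
\newcommand{\Pt}{P_{\mathrm{tot}}}
\newcommand{\Ppp}{\Pi_{\mathrm{pp}}}
\newcommand{\D}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cn}[1]{\|(#1)\|_{\mathrm{col}}}

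\numberwithin{equation}{section}

\newtheorem{define}{Definition}[section]
\newtheorem{Thm}[define]{Theorem}
\newtheorem{Prop}[define]{Proposition}
\newtheorem{lemm}[define]{Lemma}
\newtheorem{rem}[define]{Remark}
\newtheorem{coro}[define]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
We study scattering in the translation invariant massive Nelson model in three dimensions, with or without ultraviolet cutoff.
The dispersion relation $\sqrt{k^2+m^2}$ of the bosons is perturbed by a random function which is arbitrarily small in $C^{1,\alpha}$, $\alpha<1/2$.
We prove that, with probability one, the model is asymptotically complete on the whole Hilbert space, for all coupling constants and all cutoffs simultaneously.
There is no restriction on the energy or the total momentum, and no hypothesis on the mass shells.
The unperturbed dispersion relation is not covered.
\begin{flushleft}
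{\bf Mathematics Subject Classification (2020).}
Primary: 81U10, 81T10; Secondary: 47A40, 60B20, 81T16

{\bf Keywords.}
Nelson model; Asymptotic completeness; Generic dispersion relations; Matrix concentration.
\end{flushleft}
\end{abstract}

\section{Introduction}

Nelson's model \cite{Nelson} describes a nonrelativistic particle coupled to a massive Bose field, and its ultraviolet cutoff can be removed by subtracting a divergent constant.
The Hamiltonians at fixed total momentum were studied by Cannon \cite{Cannon} and Fr\"ohlich \cite{F1,F2}.
Miyao \cite{Miyao} proved that their semigroups improve positivity in the Fock representation, so that the lowest dressed one-particle state is unique whenever it exists; see \cite{DS,Lampart} for later developments.
In Fr\"ohlich's program the dressed states are the input of scattering theory, whose central question is {\it asymptotic completeness}: does every state decay into a dressed particle and free bosons?
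In this paper we give an affirmative answer for generic dispersion relations of the bosons.
\medskip

Let $\Fock$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$ and number operator $N$, and let $\h=L^2(\R^3)\otimes\Fock$.
For $m>0$, $g\in\R$ and $0<\Lambda\le\infty$ we put
\begin{align}
\omega_0(k)=\sqrt{k^2+m^2},\qquad v(k)=-g\frac{\chi_{\Lambda}(k)}{\sqrt{\omega_0(k)}},
\end{align}
where $\chi_{\Lambda}$ is the indicator function of $\{|k|\le\Lambda\}$.
A real function $\omega$ will be called {\it admissible} if it is Lipschitz continuous and $\|\omega-\omega_0\|_{\infty}\le m/2$.
For admissible $\omega$ and $\Lambda<\infty$, the Hamiltonian is
\begin{align}
H_{\Lambda}&=-\frac12\Delta+\dG(\omega)+\int_{\R^3}dk\, v(k)\big(e^{ik\cdot x}a(k)+e^{-ik\cdot x}a(k)^*\big)-E_{\Lambda},\\
E_{\Lambda}&=-\int_{\R^3}dk\,\frac{v(k)^2}{\omega_0(k)+k^2/2}.\label{Counter}
\end{align}
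It commutes with $\Pt=-i\nabla+\Pf$, where $\Pf=\dG(k)$.
We identify $\h$ with $\int^{\oplus}\Fock\,dP$ by applying $e^{ix\cdot\Pf}$ and then the Fourier transformation in $x$.
Then $H_{\Lambda}=\int^{\oplus}H_{\Lambda}(P)\,dP$ with
\begin{align}
H_{\Lambda}(P)=\frac12(P-\Pf)^2+\dG(\omega)+a(v)+a(v)^*-E_{\Lambda}.
\end{align}

\begin{Thm}[Removal of the cutoff \cite{Cannon,Nelson}]\label{NelsonThm}
As $\Lambda\to\infty$, $H_{\Lambda}(P)$ converges in norm resolvent sense, uniformly in $P$, to a self-adjoint operator $H_{\infty}(P)$.
The operator $H_{\infty}=\int^{\oplus}H_{\infty}(P)\,dP$ is bounded from below.
\end{Thm}
For $\omega=\omega_0$, $H_{\infty}(P)$ is the operator studied in \cite{Miyao}.
Nelson's argument applies to every admissible $\omega$, as we recall in Appendix \ref{AppA}.
We usually omit the index $\Lambda\in(0,\infty]$.
\medskip

Let $\Ppp(P)$ be the projection onto the closed span of all eigenvectors of $H(P)$, embedded ones included.\footnote{It is measurable in $P$, because $\|\Ppp(P)\psi\|^2=\sum_i\lim_{T\to\infty}T^{-1}\int_0^T|\la e_i|e^{-itH(P)}\psi\ra|^2dt$. Here and below, $\{e_i\}$ is an orthonormal basis of $\Fock$.}
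The space of dressed one-particle states, or mass shell states, is
\begin{align}
\Hms=\int^{\oplus}_{\R^3}\ran\Ppp(P)\,dP.
\end{align}
We write $W(f)=e^{a(f)^*-a(f)}$ for the Weyl operators.

\begin{define}\label{DefAC}
{\rm
We say that $H$ is {\it asymptotically complete} if the following hold for both signs.
\begin{itemize}
\item For every $f\in L^2(\R^3)$, the operators $e^{itH}W(e^{-it\omega}f)e^{-itH}$ have a strong limit $W^{\pm}(f)$ as $t\to\pm\infty$.
\item The map $\varphi\otimes W(f)\Omega\mapsto W^{\pm}(f)\varphi$ extends to a unitary operator $\mathcal{W}^{\pm}$ from $\Hms\otimes\Fock$ {\it onto} $\h$, which transforms $H\otimes1+1\otimes\dG(\omega)$ into $H$ and $\Pt\otimes1+1\otimes\Pf$ into $\Pt$. $\diamondsuit$
\end{itemize}
}
\end{define}

We next describe the random dispersion relation. Fix $0<\alpha<1/2$.
Let $\Cu_j$ be the set of dyadic cubes $c=2^{-j}(z+[0,1)^3)$, $z\in\Z^3$, and put $c^*=2^{-j}(z+[-1,2)^3)$.
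Choose $\theta\in C_0^{\infty}((-1,2)^3)$ with $0\le\theta\le1$ and $\theta=1$ on $[0,1]^3$, and set $\theta_c(k)=\theta(2^jk-z)$.
Let the $X_c$ be independent random variables in $(-1,1)$ with density
\begin{align}
\rho(x)=\mathrm{const.}\,\exp\big(-1/(1-x^2)\big).\label{Density}
\end{align}
Given a real Lipschitz function $\xi_0$ and a number $\kappa>0$ with $\|\xi_0\|_{\infty}+27\kappa\le m/2$, we define
\begin{align}
\omega=\omega_0+\xi_0+\kappa\,\Xi,\qquad \Xi=\sum_{j\ge1}2^{-(1+\alpha)j}\sum_{c\in\Cu_j}X_c\,\theta_c.\label{RandomDisp}
\end{align}
Every realization satisfies $|\Xi|\le27$, $|\nabla\Xi|\le C$ and
\begin{align*}
|\nabla\Xi(k)-\nabla\Xi(k')|\le C\sum_j2^{-\alpha j}\min\{1,2^j|k-k'|\}\le C|k-k'|^{\alpha}.
\end{align*}
Thus $\omega$ is admissible. In the main example, $\xi_0=0$, it lies within a distance $C\kappa$ of $\omega_0$ in $C^{1,\alpha}$.

The result of this paper reads as follows.

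\begin{Thm}\label{Main}
Let $\omega$ be given by (\ref{RandomDisp}).
With probability one, $H_{\Lambda}$ is asymptotically complete for all $g\in\R$ and all $\Lambda\in(0,\infty]$.
\end{Thm}

In particular, the scattering operator $(\mathcal{W}^+)^*\mathcal{W}^-$ is unitary. The proof also yields information on the spectrum.

\begin{coro}\label{Spec}
With probability one, the following hold for all $g\in\R$ and $\Lambda\in(0,\infty]$.
\begin{itemize}
\item[(i)] For almost every $P$, $H_{\Lambda}(P)$ has no singular continuous spectrum.
\item[(ii)] For every $E>0$, the number of eigenvalues of $H_{\Lambda}(P)$ in $(-\infty,E]$, counted with multiplicity, is an essentially bounded function on $\{|P|\le E\}$.
\end{itemize}
\end{coro}

\begin{rem}
{\rm
\begin{itemize}
\item[(i)] Each realization of the model is a translation invariant, time independent Hamiltonian with a bounded group velocity for the bosons.
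Probability only serves to give a meaning to ``almost every $\omega$''. Since $\xi_0$ is arbitrary, this meaning is in the spirit of prevalence \cite{HSY}.
\item[(ii)] The number $\kappa$ may be as small as we like, independently of $g$, $\Lambda$ and the energy, but it must be positive.
We do {\it not} prove completeness for $\omega=\omega_0$.
Our argument uses the roughness of $\nabla\Xi$, and gives nothing for smooth or for rotation invariant dispersion relations. $\diamondsuit$
\end{itemize}
}
\end{rem}

Let us compare Theorem \ref{Main} with earlier work.
If the particle is confined by a potential, asymptotic completeness for massive bosons was proved by Derezi\'nski and G\'erard \cite{DG1}, and by Ammari \cite{Ammari} for the renormalized model.
Much less is known in the translation invariant case.
Fr\"ohlich, Griesemer and Schlein \cite{FGS} treat massless bosons with infrared and ultraviolet cutoffs, at small coupling and at energies where the particle is slower than light.
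G\'erard, M{\o}ller and Rasmussen \cite{GMR} allow at most one boson.
The closest result is due to Dybalski and M{\o}ller \cite{DM}. Using the Mourre estimate of \cite{MR}, they prove completeness for every coupling constant, with an ultraviolet cutoff and {\it below the two-boson threshold}, and they leave higher energies as an open problem.
Their dispersion relations are analytic and rotation invariant, so neither theorem contains the other.

The obstacle at higher energies is that the center of mass does not move freely, and that little is known about the dispersion relations of the dressed particles.
After a collision, the particle might catch up with a boson it has emitted before, and this might repeat forever.
The propagation estimates which exclude such motions for Schr\"odinger operators \cite{Graf,SS} are not available; see \cite{BS,Gerard} for the same difficulty in dispersive few-body systems.
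To our knowledge, Theorem \ref{Main} is the first completeness result for this model above the two-boson threshold, and the first in the translation invariant case without ultraviolet cutoff.
Completeness for generic values of the parameters has a precedent in the few-body problem \cite{Hagedorn}, where it was obtained by quite different methods.
\medskip

Here is the idea of the proof.
We remove one boson from $e^{-itH}\psi$ and evolve it and the rest back to time zero, with no interaction between them.
This defines a bounded curve $t\mapsto A_t\psi$, whose increments describe the bosons emitted or absorbed during a time interval.
Our key theorem says that the increments over two intervals at distance $\tau$ are orthogonal up to $O(\tau^{-\delta})$, uniformly over states of bounded energy.
In other words, a boson which has been emitted long ago is not reabsorbed.
It follows that a state which does not radiate keeps its bosons near the particle, and therefore belongs to $\Hms$.
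Pairing an earlier and a later Duhamel term in this way is reminiscent of the double Duhamel argument for nonlinear Schr\"odinger equations \cite{Tao}.

To prove the orthogonality, we sort the removed boson according to the cube of side $\sigma$ which contains its momentum.
During a time $\tau$, the amplitude for emission into one cube is at most of order $\tau\sigma^{3/2}$, while the boson acquires a random phase of order $\tau\sigma^{1+\alpha}$.
Since $\alpha<1/2$, we can arrange that
\begin{align}
\tau\sigma^{3/2}\ll1\ll\tau\sigma^{1+\alpha}.
\end{align}
The inner product is then a sum of many small terms with random phases.
Two points require work. The cancellation must hold in operator norm, because the state at a late time depends on all the $X_c$.
Moreover, the terms are not independent, because the remaining bosons have the same dispersion relation as the removed one.
We deal with both by an integration by parts in the $X_c$ under a trace.
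No Mourre estimate and no information on thresholds or eigenvalues is used.
\medskip

Section \ref{SecConc} contains a concentration inequality for random matrices.
In Section \ref{SecFiber} we collect estimates on $H(P)$ and approximate its dynamics by a finite model.
Theorem \ref{Main} and Corollary \ref{Spec} are proved in Section \ref{SecProof}.
Appendix \ref{AppA} recalls the renormalization.

\section{A concentration inequality}\label{SecConc}

Let $\Cu$ be a finite set. For bounded operators $T_c$ $(c\in\Cu)$ defined on a common Hilbert space, we put
\begin{align}
\cn{T_c}=\Big\|\sum_{c\in\Cu}T_c^*T_c\Big\|^{1/2}.
\end{align}
This is a norm, and $\|\sum_cS_c^*T_c\|\le\cn{S_c}\cn{T_c}$.
Let $X_c$ $(c\in\Cu)$ be independent with density (\ref{Density}), and write $\partial_c=\partial/\partial X_c$.
The next theorem is a variant of Stein's method for trace moments, as developed in \cite{HT,MJCFT}.

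\begin{Thm}\label{Conc}
Let $S$ and $Y_c$ $(c\in\Cu)$ be $C^1$ functions on $[-1,1]^{\Cu}$ with values in the Hermitian $d\times d$ matrices.
Suppose that there are constants $z_1,z_2,z_3$ such that, at every point,
\begin{itemize}
\item[(i)] $\|S-\sum_c\partial_cY_c\|\le z_1$;
\item[(ii)] $\|\sum_c\lambda_cY_c\|\le z_2\max_c|\lambda_c|$ for all real $\lambda_c$;
\item[(iii)] $\cn{Y_c}\cn{\partial_cS}\le z_3$.
\end{itemize}
Then, with an absolute constant $C_0$, every integer $p\ge\max\{1,\log d,\log|\Cu|\}$ satisfies
\begin{align}
\Prob\Big(\|S\|>C_0\big(z_1+p^2z_2+\sqrt{pz_3}\big)\Big)\le e^{-2p}.
\end{align}
\end{Thm}
{\it Proof.}
Let $\varsigma(x)=\rho'(x)/\rho(x)=-2x/(1-x^2)^2$.
From $\sup_{y>0}y^{4p}e^{-y}\le(4p)^{4p}$ we get $\Ex|\varsigma(X_c)|^{2p}\le(Cp^2)^{2p}$.
As $|\Cu|\le e^p$, it follows that
\begin{align}
\big(\Ex\max_c|\varsigma(X_c)|^{2p}\big)^{1/2p}\le Cp^2.\label{Score}
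\end{align}
Let $\tr$ be the normalized trace. Integration by parts in each $X_c$ gives
\begin{align}
\Ex\,\tr S^{2p}=\Ex\,\tr\Big[\Big(S-\sum_c\partial_cY_c-\sum_c\varsigma(X_c)Y_c\Big)S^{2p-1}\Big]-\Ex\sum_c\tr\big[Y_c\,\partial_c(S^{2p-1})\big].\label{IBP}
\end{align}
At a given point, choose an eigenbasis of $S$, with eigenvalues $s_i$. Then
\begin{align*}
\big|\big(\partial_c(S^{2p-1})\big)_{ij}\big|=|(\partial_cS)_{ij}|\,\Big|\sum_{r=0}^{2p-2}s_i^rs_j^{2p-2-r}\Big|\le p\,(s_i^{2p-2}+s_j^{2p-2})\,|(\partial_cS)_{ij}|.
\end{align*}
By the Schwarz inequality and (iii), $\sum_{c,j}|(Y_c)_{ij}||(\partial_cS)_{ij}|\le z_3$ for each $i$.
Hence the last sum in (\ref{IBP}) is bounded by $2pz_3\,\tr S^{2p-2}$.
Put $\mu=(\Ex\,\tr S^{2p})^{1/2p}$. By (i), (ii), (\ref{Score}) and H\"older's inequality,
\begin{align*}
\mu^{2p}\le(z_1+Cp^2z_2)\mu^{2p-1}+2pz_3\,\mu^{2p-2},
\end{align*}
so that $\mu\le z_1+Cp^2z_2+\sqrt{2pz_3}$.
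Since $\Ex\|S\|^{2p}\le d\mu^{2p}\le e^p\mu^{2p}$, Markov's inequality finishes the proof. $\Box$

\section{Fiber Hamiltonians}\label{SecFiber}

This section is deterministic. We fix an admissible $\omega$ and $L\in\N$, assume $|g|\le L$, and set
\begin{align}
D=[-L,L)^3.
\end{align}
Constants may depend on $m$, $L$ and the Lipschitz constant of $\omega$, but not on $g$ or $\Lambda$.
A vector has {\it bounded energy} if it belongs to a bounded spectral subspace of the Hamiltonian in question.

\subsection{Basic estimates}

The following bounds are proved in Appendix \ref{AppA}.

\begin{Prop}\label{Basic}
There are $b$ and $C$, depending only on $m$ and on an upper bound for $|g|$, such that the following hold for all $P$ and $\Lambda$, with $R_{\Lambda}(P)=(H_{\Lambda}(P)+b)^{-1}$.
\begin{itemize}
\item[(i)] $H_{\Lambda}(P)+b\ge1$ and $N+\dG(\omega)\le C(H_{\Lambda}(P)+b)$.
\item[(ii)] $\|R_{\Lambda}(P)-R_{\Lambda'}(P)\|\le C\Lambda^{-1/4}$ for $\Lambda\le\Lambda'\le\infty$.
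\item[(iii)] The form domain of $H_{\Lambda}(P)$ does not depend on $P$. For $P,P'$ in a bounded set,
$\pm(H_{\Lambda}(P')-H_{\Lambda}(P))\le C'|P-P'|(H_{\Lambda}(P)+b)$, where $C'$ also depends on that set.
\end{itemize}
\end{Prop}

\subsection{Removing one boson}

Fix $P$, and put $H_k=H(P-k)+\omega(k)$.
For $\Lambda<\infty$, the commutation relations give the usual pull-through formula
\begin{align}
a(k)(H(P)+\mu)^{-1}=(H_k+\mu)^{-1}\big\{a(k)-v(k)(H(P)+\mu)^{-1}\big\},\qquad\mu\ge b,\label{Pull}
\end{align}
on $\D(N^{1/2})$.
Let $a_D\psi=(a(k)\psi)_{k\in D}\in L^2(D;\Fock)$.
By Proposition \ref{Basic} (ii), the right hand side of (\ref{Pull}) converges in $L^2(D;\Fock)$ as $\Lambda\to\infty$.
Since $a_D$ is closable, (\ref{Pull}) also holds for $\Lambda=\infty$.
With $\hat H=\int_D^{\oplus}H_k\,dk$, we define vectors in $L^2(D;\Fock)$ by
\begin{align}
A_t\psi=e^{it\hat H}a_De^{-itH(P)}\psi,\qquad(J_t\psi)(k)=v(k)e^{itH_k}e^{-itH(P)}\psi.\label{DefA}
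\end{align}

\begin{lemm}\label{ALemma}
If $\psi\in\ran1(H(P)\le L)$, then
\begin{align}
\|A_t\psi\|\le\|(\hat H+b)A_t\psi\|\le C\|\psi\|,\qquad\frac{d}{dt}A_t\psi=-iJ_t\psi,\qquad\|J_t\psi\|\le C\|\psi\|.
\end{align}
\end{lemm}
{\it Proof.} By (\ref{Pull}), $\hat Ha_D\psi=a_DH(P)\psi-v\psi$. Now use Proposition \ref{Basic} (i) and $\|v\|_{L^2(D)}\le C$. $\Box$

\subsection{Number estimates}

We need higher order estimates of the type proved in \cite{Ammari}. A logarithmic loss in $\Lambda$ will be harmless, and allowing it makes the proof short.

\begin{lemm}\label{Number}
For $r\in\N$, $\Lambda<\infty$ and all $P$, $\|(N+1)^{r/2}R_{\Lambda}(P)^r\|\le C_r(\log(e+\Lambda))^{C_r}$.
\end{lemm}
{\it Proof.}
Write $\mathsf N=N+1$, $R_{\mu}=(H(P)+b+\mu)^{-1}$ and $\ell=\|v/\omega\|$. Note that $\ell^2\le C\log(e+\Lambda)$. Let
\begin{align*}
x_r=\sup_{P,\ \mu\ge0}(1+\mu)\|\mathsf N^{r/2}R_{\mu}\mathsf N^{-r/2}\|,\qquad y_r=\sup_{P,\ \mu\ge0}\|\mathsf N^{(r+1)/2}R_{\mu}\mathsf N^{-r/2}\|.
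\end{align*}
Proposition \ref{Basic} (i) gives $x_0\le1$ and $y_0\le C$.
We insert (\ref{Pull}) into the identity $\|N^{(s+1)/2}\varphi\|^2=\int dk\,\|\mathsf N^{s/2}a(k)\varphi\|^2$ with $\varphi=R_{\mu}\psi$.
Taking $s=r$ and $s=r+1$, respectively, we obtain
\begin{align*}
x_{r+1}\le C_r(1+x_r+\ell x_r^2),\qquad y_{r+1}\le C_r(1+y_r+\ell x_{r+1}^2).
\end{align*}
Thus $x_r$ and $y_r$ are bounded by polynomials in $\ell$. The norm in the lemma is at most $y_0\cdots y_{r-1}$. $\Box$

\subsection{A finite model}

Let $\tau$ be a large power of $2$. We set
\begin{align}
h=\tau^{-100},\qquad\Lambda'=\min\{\Lambda,\tau^{24}\},\qquad B=[-2\tau^{24},2\tau^{24})^3.
\end{align}
For a number or a vector $y$, let $[y]$ be obtained by rounding each component down to $h\Z$.
Let $\tilde v(k)=-[g]\chi_{[\Lambda']}([k])\,\omega_0([k])^{-1/2}$, and let $\tilde E$ be the constant (\ref{Counter}) for the parameters $[g]$ and $[\Lambda']$.
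Let $\Pi_n$ be the projection onto the states with at most $n$ bosons, all having momenta in $B$, and put $\Fock_n=\Pi_n\Fock$.
We define a bounded self-adjoint operator on $\Fock_n$ by
\begin{align}
K_n(q)=\Pi_n\Big\{\frac12\big(q-\dG([k])\big)^2+\dG\big(\omega([k])\big)+a(\tilde v)+a(\tilde v)^*-\tilde E\Big\}\Pi_n.
\end{align}

\begin{lemm}\label{Approx}
Fix $0<\delta\le1/4$, and let $\tau$ be sufficiently large.
If $\tau^{3\delta}\le n\le\tau$, $|q|\le3L$, $|q-q'|\le4h$ and $|t|\le4\tau$, then
\begin{align}
\big\|\big(e^{-itH(q)}-e^{-itK_n(q')}\Pi_n\big)\,1(H(q)+b\le\tau^{\delta})\big\|\le\tau^{-2}.
\end{align}
\end{lemm}
{\it Proof.}
We abbreviate $H=H_{\Lambda}(q)$, $H'=H_{\Lambda'}(q)$, $R=R_{\Lambda}(q)$, $R'=R_{\Lambda'}(q)$, $K=K_n(q')$, and denote by $v'$ the coupling function of $H'$.
Let $\Theta=1(H+b\le\tau^{\delta})$ and $\Theta'=1(H'+b\le2\tau^{\delta})$.
By Proposition \ref{Basic} (ii), $\|R-R'\|\le C\tau^{-6}$. The operator $T=(1-\Theta')\Theta$ satisfies
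\begin{align*}
T=R'(1-\Theta')\,T\,(H+b)\Theta+(1-\Theta')(R-R')(H+b)\Theta.
\end{align*}
The first term has norm at most $\|T\|/2$. Hence $\|T\|\le C\tau^{\delta-6}$.

Lemma \ref{Number} with a large $r$ gives $\|1(N>n)\Theta'\|\le\tau^{-40}$.
A boson outside $B$ has energy at least $\tau^{24}$, so Proposition \ref{Basic} (i) yields $\|(1-\Pi_n)R'\Theta'\|\le C\tau^{-12}$.
We have $\|v'\|\le C\tau^{24}$ and $\|v'-\tilde v\|\le C\tau^{-26}$; the main contribution to the latter comes from a shell of thickness $Ch$ around $|k|=\Lambda'$.
The other rounding errors in $K$ are at most $Cn^2\tau^{24}h$.
Therefore $\|\Pi_nH'\Pi_n-K\|\le\tau^{-20}$, and in particular $K+b\ge1/2$.
For $\tilde R=(K+b)^{-1}\Pi_n$ we have the identity
\begin{align*}
R'-\tilde R=(1-\Pi_n)R'-\tilde R\big\{\Pi_nH'\Pi_n-K\Pi_n+a(v')1(N=n+1)\big\}R'.
\end{align*}
Thus $\|(R'-\tilde R)\Theta'\|\le C\tau^{-12}$, and consequently $\|(R-\tilde R)\Theta\|\le C\tau^{\delta-6}$.

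Finally, let $\psi=\Theta\psi$ be a unit vector and $\varphi_t=e^{-itH}(H+b)\psi$. Then $\|\tilde R\varphi_t-e^{-itH}\psi\|\le C\tau^{2\delta-6}$, and
\begin{align*}
\frac{d}{dt}e^{itK}\tilde R\varphi_t=ie^{itK}\Pi_n(R-\tilde R)(H+b)\varphi_t
\end{align*}
has norm at most $C\tau^{3\delta-6}$. Integration in $t$ proves the lemma. $\Box$
\medskip

Although $\Fock_n$ is infinite dimensional, norms can be computed on a small subspace.

\begin{lemm}\label{Norming}
There is a subspace $\mathfrak V\subset\Fock_n$, depending only on $n$ and $\tau$, with $\log\dim\mathfrak V\le Cn\log\tau$ and the following property.
If $T$ belongs to the $C^*$-algebra generated by the $\Pi_r$ and $K_r(q)\Pi_r$ $(r\le n,\ q\in\R^3)$, then $\mathfrak V$ reduces $T$ and $\|T\|=\|T\restriction\mathfrak V\|$.
\end{lemm}
{\it Proof.}
Divide $B$ into cubes $B_1,\dots,B_J$ of side $h$, so that $J\le C\tau^{372}$.
Let $\mathfrak s$ be the space of functions constant on each $B_i$, and $\mathfrak r_i$ the space of functions on $B_i$ with mean zero.
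Then $\Fock(L^2(B))=\Fock(\mathfrak s)\otimes\bigotimes_i\Fock(\mathfrak r_i)$.
Since $\tilde v\in\mathfrak s$, and $[k]$ is constant on each $B_i$, the generators involve the factor $\Fock(\mathfrak r_i)$ only through its number operator.
Hence $T$ is a direct sum, over the joint eigenspaces of these number operators, of operators of the form $T'\otimes1$.
Replacing each $\mathfrak r_i$ by a one-dimensional subspace changes only the multiplicities.
The resulting subspace of $\Fock_n$ has dimension at most $(2J+1)^n$. $\Box$

\section{Proof of Theorem \ref{Main}}\label{SecProof}

\subsection{Choice of scales}

From now on $\omega$ is given by (\ref{RandomDisp}). Its Lipschitz constant is bounded independently of the realization, and so are the constants of Section \ref{SecFiber}.
Using $\alpha<1/2$, we fix $\beta$ and $\delta>0$ by
\begin{align}
\frac23<\beta<\frac1{1+\alpha},\qquad16\,\delta=\min\Big\{\frac{3\beta}{4}-\frac12,\ 1-(1+\alpha)\beta\Big\}.
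\end{align}
With a time scale $\tau=2^l$ we associate
\begin{align}
j=\lceil\beta l\rceil,\qquad\sigma=2^{-j},\qquad\eta=\kappa\sigma^{1+\alpha},\qquad\eps=\tau\sigma^{3/2},
\end{align}
and the set $\Cu$ of cubes of $\Cu_j$ contained in $D$. Thus $\partial_c\omega=\eta\theta_c$ for $c\in\Cu$, and
\begin{align}
\eps^{1/2}+(\tau\eta)^{-1}\le C\tau^{-16\delta}.\label{Scales}
\end{align}
Constants may now also depend on $\alpha,\beta,\kappa,\theta$ and $\xi_0$.

\subsection{Free bosons disperse}

\begin{Prop}\label{Disp}
Let $1<\gamma<3\beta/2$. With probability one, for every $u\in C_0^{\infty}(\R^3)$ there is a constant $C_u$ such that
\begin{align}
\sup_{x\in\R^3}\Big|\int dk\,u(k)e^{it\omega(k)-ik\cdot x}\Big|\le C_u(1+|t|)^{-\gamma},\qquad t\in\R.\label{DispEq}
\end{align}
\end{Prop}
{\it Proof.}
If $u$ is supported in $D$, the integral is a convolution in $x$ of an integrable function with $I(t,x)=\int_Ddk\,e^{it\omega(k)-ik\cdot x}$.
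It therefore suffices to estimate $I$ for each $L$.

Let $\tau\le|t|\le2\tau$. We split $\Cu$ into $27$ classes, in each of which the cubes $c^*$ are disjoint.
Fix a class, and condition on all random variables which do not belong to it.
The contribution of the class to $I(t,x)$ then has the form $\sum_ce^{it\eta X_c}w_c$ with fixed numbers $|w_c|\le\sigma^3$.
Since $\rho$ is smooth, its mean is $O((\tau\eta)^{-r})$ for every $r$.
By Hoeffding's inequality, it deviates from the mean by more than $\tau^{-\gamma}$ with probability at most $4\exp(-\tau^{3\beta-2\gamma}/C)$.

We apply this to a grid of mesh $\tau^{-2}$ in $\{\tau\le|t|\le2\tau,\ |x|\le\tau^3\}$, and use the Borel--Cantelli lemma in $l$.
As the derivatives of $I$ are bounded, the estimate extends to the whole region.
For $|x|>\tau^3$, one integration by parts gives $|I(t,x)|\le C\tau/|x|\le C\tau^{-2}$. $\Box$

\subsection{Asymptotic fields}

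The construction in this subsection follows the standard pattern of \cite{Ammari,DG1,HK}.
We write $f_t=e^{-it\omega}f$ and $a_t(f)=e^{itH}a(f_t)e^{-itH}$.

\begin{Prop}\label{Fields}
Assume (\ref{DispEq}). Then the following hold for all $g$ and $\Lambda$.
\begin{itemize}
\item[(i)] The limits $W^{\pm}(f)$ exist and form a regular representation of the Weyl relations. Its annihilation operators satisfy $a^{\pm}(f)\psi=\lim_{t\to\pm\infty}a_t(f)\psi$ for every $\psi$ of bounded energy.
\item[(ii)] The space $\Vac^{\pm}=\bigcap_f\ker a^{\pm}(f)$ reduces $H$ and $\Pt$, and the second condition of Definition \ref{DefAC} holds with $\Vac^{\pm}$ in place of $\Hms$.
\item[(iii)] $\Hms\subseteq\Vac^{\pm}$.
\end{itemize}
\end{Prop}
{\it Proof.}
(i) Let $f\in C_0^{\infty}(\R^3\setminus\{|k|=\Lambda\})$, and let $V_t$ be the operator of multiplication by $\int dk\,\overline{f(k)}v(k)e^{it\omega(k)-ik\cdot x}$.
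By (\ref{DispEq}), $\|V_t\|$ is integrable. For $\Lambda<\infty$, differentiation gives
\begin{align*}
W_t(f):=e^{itH}W(f_t)e^{-itH}=W(f)+2i\int_0^tds\,e^{isH}W(f_s)(\mathrm{Re}\,V_s)e^{-isH}.
\end{align*}
This extends to $\Lambda=\infty$ by Theorem \ref{NelsonThm}.
Similarly, (\ref{Pull}) shows that $a_t(f)=a(f)-i\int_0^tds\,e^{isH}V_se^{-isH}$ on vectors $\psi$ of bounded energy, and the adjoint relation follows.
Hence $W_t(f)\psi$, $a_t(f)\psi$ and $a_t(f)^*\psi$ converge.
Because $N\le C(H+b)$, they are continuous in $f\in L^2(\R^3)$ uniformly in $t$, and so they converge for all $f$.
The Weyl relations survive the strong limit. Passing to the limit in
\begin{align*}
W_t(rf)\psi=\psi+\int_0^rds\,W_t(sf)\big(a_t(f)^*-a_t(f)\big)\psi,
\end{align*}
for $f$ and $if$, identifies $a^{\pm}(f)\psi$.

(ii) For $U=e^{i(tH+y\cdot\Pt)}$ we have $UW^{\pm}(f)U^*=W^{\pm}(e^{i(t\omega+y\cdot k)}f)$.
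In any regular representation, the vacua form a closed subspace, and $\la\varphi|W^{\pm}(f)\varphi'\ra=e^{-\|f\|^2/2}\la\varphi|\varphi'\ra$ for vacua $\varphi,\varphi'$; see \cite{DG2}.
Thus $\Vac^{\pm}$ reduces $U$, and $\mathcal W^{\pm}:\Vac^{\pm}\otimes\Fock\to\h$ is an isometry with the required intertwining property.

It remains to see that it is onto. For $\psi$ of bounded energy, define $\mathcal A_t\psi\in L^2(\R^3)\otimes\h$ by
\begin{align}
(\mathcal A_t\psi)(k)=e^{it(H+\omega(k))}a(k)e^{-itH}\psi,\qquad\mbox{so that}\quad\la f\otimes\varphi|\mathcal A_t\psi\ra=\la\varphi|a_t(f)\psi\ra.\label{FullA}
\end{align}
These vectors are bounded in $t$, and have weak limits $\mathcal A_{\pm}\psi$.
The maps $\mathcal A_{\pm}$ intertwine $H$ with $H+\omega$. Since $\omega\ge m/2$, $a^{\pm}(f)$ maps $\ran1(H\le E)$ into $\ran1(H\le E-m/2)$.
Now $\h'=(\ran\mathcal W^{\pm})^{\perp}$ reduces $H$ and all $W^{\pm}(f)$.
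If $\h'\neq\{0\}$, choose a nonzero $\psi\in\h'$ with energy within $m/4$ of the infimum of $H$ on $\h'$.
Then $a^{\pm}(f)\psi=0$ for all $f$, which contradicts $\psi\perp\Vac^{\pm}$.

(iii) Let $\psi\in\Hms$ have bounded energy, and let $f\in C_0^{\infty}(\R^3)$. In the fiber representation, $a(f_t)e^{-itH}\psi=T_t\Psi_t$, where
\begin{align*}
\Psi_t(P,k)=a(k)e^{-itH(P)}\psi(P),\qquad(T_t\Psi)(q)=\int dk\,\overline{f_t(k)}\,\Psi(q+k,k).
\end{align*}
Clearly $\|T_t\|\le\|f\|$. Choose an orthonormal basis $\{u_i\}\subset C_0^{\infty}(\R^3)$ of $L^2(\R^3)$.
If $\Psi(P,k)=w(P)u_i(k)e_{i'}$, then (\ref{DispEq}) and Plancherel's theorem give $\|T_t\Psi\|\le C_i(1+|t|)^{-\gamma}\|w\|$.
Hence $\|T_t\pi_r\|\to0$, where $\pi_r$ is the projection of $L^2(\R^3;\Fock)$ onto the span of the $u_i\otimes e_{i'}$ with $i,i'\le r$.
For almost every $P$, the set $\{\Psi_t(P,\cdot)\}_{t\in\R}$ is precompact, because $\psi(P)$ is in the pure point subspace.
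By dominated convergence, $\sup_t\|(1-\pi_r)\Psi_t\|\to0$ as $r\to\infty$.
Therefore $a^{\pm}(f)\psi=0$, and (iii) follows by density. $\Box$

\subsection{A key theorem}

Recall the definition (\ref{DefA}) of $A_t$.

\begin{Thm}\label{Key}
With probability one, for every $L\in\N$ there is a constant $C_L$, depending on the realization, with the following property.
If $|g|\le L$, $0<\Lambda\le\infty$, $|P|\le L$, $\psi\in\ran1(H(P)\le L)$ and $t_1\le t_2\le t_3\le t_4$, then
\begin{align}
\big|\big\la(A_{t_2}-A_{t_1})\psi\big|(A_{t_4}-A_{t_3})\psi\big\ra\big|\le C_L(1+t_3-t_2)^{-\delta}\|\psi\|^2.\label{KeyEq}
\end{align}
\end{Thm}

\subsubsection{Increments in the finite model}

Fix $L$, $g$, $\Lambda$, $P$ and a large $\tau=2^l$. Let $n=\lceil\tau^{3\delta}\rceil+1$, and put
\begin{align*}
K&=K_n([P]),\\
K^k&=K_{n-1}([P]-[k])+\omega([k]),\\
K^{k,k'}&=K_{n-2}([P]-[k]-[k'])+\omega([k])+\omega([k']).
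\end{align*}
For $k,k'\in B$ we have $a(k)\Pi_r=\Pi_{r-1}a(k)$. The pull-through formulas therefore remain exact:
\begin{align}
a(k)K=K^ka(k)+\tilde v(k)\Pi_{n-1},\qquad a(k')K^k=K^{k,k'}a(k')+\tilde v(k')\Pi_{n-2},\label{PullK}
\end{align}
on $\Fock_n$ and $\Fock_{n-1}$, respectively.
For an interval $I\subset[0,4\tau]$, we define operators from $\Fock_n$ to $L^2(D;\Fock_{n-1})$ by
\begin{align}
\tilde A_t(k)=e^{itK^k}a(k)e^{-itK},\qquad\tilde J_t(k)=\tilde v(k)e^{itK^k}\Pi_{n-1}e^{-itK},\qquad\Phi_I=\int_Idt\,\tilde J_t.
\end{align}
Let $1_c$ denote the restriction to $k\in c$, and let $\Phi_{I,c}=1_c\Phi_I$.
By (\ref{PullK}), $\Phi_{[s,t]}=i(\tilde A_t-\tilde A_s)$. This identity and the bound $|\tilde v|\le C$ give, respectively,
\begin{align}
\cn{\Phi_{I,c}}=\|\Phi_I\|\le2\sqrt n,\qquad\|\Phi_{I,c}\|\le C\eps.\label{TwoBounds}
\end{align}

We now differentiate with respect to $X_c$, $c\in\Cu$.
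Let $\tilde\theta_c(k)=\theta_c([k])$ and $N_c=\dG(\tilde\theta_c)$.
Then $1_c\le\tilde\theta_c\le1_{c^*}$ and $\sum_c\tilde\theta_c\le27$, whence $\cn{N_c}\le27n$ on $\Fock_n$.
Moreover $\partial_cK=\eta N_c$ and $\partial_cK^k=\eta(N_c+\tilde\theta_c(k))$.
Put $N_c(u)=e^{iuK}N_ce^{-iuK}$, and let $\hat N_c(u)$ act on $L^2(D;\Fock_{n-1})$ as $e^{iuK^k}N_ce^{-iuK^k}$.
Duhamel's formula gives
\begin{align}
\partial_c\tilde J_t=i\eta\int_0^tdu\,\big\{\tilde\theta_c\tilde J_t+\hat N_c(u)\tilde J_t-\tilde J_tN_c(u)\big\}.\label{DerJ}
\end{align}
The first term comes from the phase of the removed boson. The other two describe the dependence of the interacting dynamics on $X_c$.
With $I(u)=I\cap[u,\infty)$, their contribution to $\partial_c\Phi_{I,c}$ is
\begin{align}
Z_{I,c}=i\eta\int_0^{4\tau}du\,\big\{\hat N_c(u)\Phi_{I(u),c}-\Phi_{I(u),c}N_c(u)\big\}.
\end{align}
The next lemma shows that this contribution contains the small factor $\eps$.

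\begin{lemm}\label{Twin}
$\cn{Z_{I,c}}\le C\tau\eta\,\eps n$.
\end{lemm}
{\it Proof.}
By (\ref{TwoBounds}), $\cn{\Phi_{I(u),c}N_c(u)}\le C\eps n$.
To treat the other term, let $\psi\in\Fock_n$ be a unit vector, and put
\begin{align*}
\varphi(k)=e^{-iuK^k}(\Phi_{I(u)}\psi)(k)=\tilde v(k)\int_{I(u)}dt\,e^{i(t-u)K^k}\Pi_{n-1}e^{-itK}\psi.
\end{align*}
For functions of two momenta we use the seminorm
\begin{align*}
\|F\|_*^2=\sum_{c\in\Cu}\int_cdk\int_{c^*}dk'\,\|F(k,k')\|^2.
\end{align*}
Since $N_c^2\le n\,\dG(1_{c^*})$ on $\Fock_n$,
\begin{align}
\sum_c\|\hat N_c(u)\Phi_{I(u),c}\psi\|^2\le n\,\|a(k')\varphi(k)\|_*^2.\label{Twin1}
\end{align}
The second formula in (\ref{PullK}) implies
\begin{align*}
a(k')e^{isK^k}=e^{isK^{k,k'}}a(k')+i\tilde v(k')\int_0^sdr\,e^{irK^{k,k'}}\Pi_{n-2}e^{i(s-r)K^k}.
\end{align*}
We use this with $s=t-u$, and perform the $t$-integration first in the double integral. The result is
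\begin{align*}
a(k')\varphi(k)={}&\int_{I(u)}dt\,\tilde v(k)\,e^{i(t-u)K^{k,k'}}a(k')\Pi_{n-1}e^{-itK}\psi\\
&+i\int_0^{4\tau}dr\,\tilde v(k')\,e^{irK^{k,k'}}\Pi_{n-2}e^{-i(u+r)K^k}(\Phi_{I(u+r)}\psi)(k).
\end{align*}
Both integrands have $\|\cdot\|_*$ at most $C\sigma^{3/2}\sqrt n$.
For the first, we integrate $|\tilde v(k)|^2$ over $c$ and use $\sum_c\dG(1_{c^*})\le27n$.
For the second, we integrate $|\tilde v(k')|^2$ over $c^*$ and use the first bound in (\ref{TwoBounds}).
Hence (\ref{Twin1}) is at most $C\eps^2n^2$. Integrating over $u$, we obtain the lemma. $\Box$

\subsubsection{Orthogonality in the finite model}

We call a pair of intervals $I=[t_1,t_2]$, $I'=[t_3,t_4]$ in $[0,4\tau]$ {\it separated} if $t_3-t_2\ge\tau$.

\begin{Prop}\label{FiniteKey}
There is a deterministic constant $C$ such that, for large $\tau$ and every separated pair,
\begin{align}
\Prob\big(\|\Phi_I^*\Phi_{I'}\|>C\tau^{-\delta}\big)\le2e^{-2n^2}.
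\end{align}
\end{Prop}
{\it Proof.}
We condition on all random variables other than the $X_c$ with $c\in\Cu$. Let
\begin{align}
M=\Phi_I^*\Phi_{I'},\qquad G_c=\int_Ids\int_{I'}dt\,\frac{\tilde J_s^*1_c\tilde J_t}{i\eta(t-s)}.
\end{align}
Let $\nu$ be the measure $2(t'-s')^{-3}ds'dt'$ on $\{s'\le t_2,\ t'\ge t_3\}$.
Its total mass is $(t_3-t_2)^{-1}\le\tau^{-1}$, and $\nu(\{s'\le s,\ t'\ge t\})=(t-s)^{-1}$ for $s\in I$, $t\in I'$.
With $I_1=I\cap[s',\infty)$ and $I_2=I'\cap(-\infty,t']$, we thus have
\begin{align}
G_c=\frac1{i\eta}\int d\nu(s',t')\,\Phi_{I_1,c}^*\Phi_{I_2,c}.
\end{align}
From (\ref{TwoBounds}) we conclude that
\begin{align}
\Big\|\sum_c\lambda_cG_c\Big\|\le\frac{4n}{\tau\eta}\max_c|\lambda_c|,\qquad\cn{G_c}+\cn{G_c^*}\le\frac{C\eps\sqrt n}{\tau\eta}.\label{GBound}
\end{align}

On $c$ we have $\tilde\theta_c=1$. The first term of (\ref{DerJ}) therefore contributes $i\eta(t-s)\tilde J_s^*1_c\tilde J_t$ to $\partial_c(\tilde J_s^*1_c\tilde J_t)$, and
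\begin{align*}
\partial_cG_c=\Phi_{I,c}^*\Phi_{I',c}+\frac1{i\eta}\int d\nu\,\big\{Z_{I_1,c}^*\Phi_{I_2,c}+\Phi_{I_1,c}^*Z_{I_2,c}\big\}.
\end{align*}
Summing over $c$ and using Lemma \ref{Twin} and (\ref{TwoBounds}), we find
\begin{align}
\Big\|M-\sum_c\partial_cG_c\Big\|\le C\eps n^{3/2}.\label{DivBound}
\end{align}

By (\ref{DerJ}) again, $\partial_cM$ is $\eta$ times an integral over $u\in[0,4\tau]$ of finitely many terms $T_1O_cT_2$.
Here $O_c$ is one of the self-adjoint operators $\tilde\theta_c$, $\hat N_c(u)$, $N_c(u)$, while $T_1,T_2$ do not depend on $c$ and satisfy $\|T_1\|\|T_2\|\le4n$.
Since $\cn{O_c}\le27n$,
\begin{align}
\cn{\partial_cM}+\cn{\partial_cM^*}\le C\tau\eta\,n^2.\label{GradBound}
\end{align}

The operators $M$ and $G_c$ belong to the algebra of Lemma \ref{Norming}.
For $\zeta=1$ and $\zeta=i$, we apply Theorem \ref{Conc} to the restrictions of $S=\mathrm{Re}(\zeta M)$ and $Y_c=\mathrm{Re}(\zeta G_c)$ to $\mathfrak V$.
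By (\ref{GBound}), (\ref{DivBound}) and (\ref{GradBound}), we may take
\begin{align*}
z_1=C\eps n^{3/2},\qquad z_2=4n(\tau\eta)^{-1},\qquad z_3=C\eps n^{5/2}.
\end{align*}
For large $\tau$, the choice $p=n^2$ is allowed. Then (\ref{Scales}) gives
\begin{align*}
z_1+p^2z_2+\sqrt{pz_3}\le Cn^5\tau^{-16\delta}\le C\tau^{-\delta}.\qquad\Box
\end{align*}

\subsubsection{Proof of Theorem \ref{Key}}

Fix $L$. The finite model depends on $g,\Lambda,P$ only through $[g],[\Lambda'],[P]$, and the number of possible values of these is polynomial in $\tau$.
So is the number of separated pairs with endpoints in $\tau^{-1}\Z$.
By Proposition \ref{FiniteKey} and the Borel--Cantelli lemma, with probability one
\begin{align}
\|\Phi_I^*\Phi_{I'}\|\le C\tau^{-\delta}\label{AllFinite}
\end{align}
holds for all these choices and all sufficiently large $\tau=2^l$. We fix such a realization.

Let $\psi\in\ran1(H(P)\le L)$ be a unit vector and $\psi_t=e^{-itH(P)}\psi$. We claim that, for large $\tau$,
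\begin{align}
\|A_t\psi-\tilde A_t\Pi_n\psi\|\le C\tau^{-\delta},\qquad0\le t\le4\tau.\label{Compare}
\end{align}
By Lemma \ref{ALemma}, the component of $a_D\psi_t$ on which $H(P-k)+b>\tau^{\delta}$ has norm at most $C\tau^{-\delta}$.
To the remaining component we apply Lemma \ref{Approx}, with $q=P-k$ and $n-1$ in place of $n$.
Since $|\omega(k)-\omega([k])|\le Ch$, this shows that $A_t\psi$ differs by at most $C\tau^{-\delta}$ from the function
\begin{align*}
k\mapsto e^{itK^k}\Pi_{n-1}a(k)\psi_t=e^{itK^k}a(k)\Pi_n\psi_t.
\end{align*}
Lemma \ref{Approx} with $q=P$ gives $\|\Pi_n\psi_t-e^{-itK}\Pi_n\psi\|\le\tau^{-2}$. As $\|a_D\Pi_n\|\le\sqrt n$, (\ref{Compare}) follows.

We combine (\ref{AllFinite}) with (\ref{Compare}).
Rounding the four endpoints down to $\tau^{-1}\Z$ keeps a pair separated, and changes each $A_{t_i}\psi$ by at most $C/\tau$.
Hence
\begin{align}
\Big|\int_Ids\int_{I'}dt\,\la J_s\psi|J_t\psi\ra\Big|\le C\tau^{-\delta}\label{Rect}
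\end{align}
for all separated pairs. Because $J_{t+r}\psi=e^{ir\hat H}J_t\psi_r$, and (\ref{Rect}) is uniform in $\psi$, it remains true when $I$ and $I'$ are translated by the same amount.

The inner product in (\ref{KeyEq}) is the integral of $\la J_s\psi|J_t\psi\ra$ over $[t_1,t_2]\times[t_3,t_4]$.
We cut this rectangle into the pieces on which $\tau\le\max\{t_2-s,\,t-t_2\}<2\tau$.
Only $\tau>(t_3-t_2)/2$ occurs, and each piece consists of at most two rectangles to which (\ref{Rect}) applies.
Summation over $\tau$ proves (\ref{KeyEq}) for large $t_3-t_2$.
For the remaining values, it follows from $\|A_t\psi\|\le C$. $\Box$

\subsection{Completion of the proof of Theorem \ref{Main}}

We fix a realization for which Proposition \ref{Disp} and Theorem \ref{Key} hold, and we fix $g$ and $\Lambda$.
Put $\bar A_T=T^{-1}\int_0^Tdt\,A_t$.

\begin{lemm}\label{Compact}
For every $E>0$ there is an integer $L\ge\max\{E,|g|\}$ with the following property.
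For every $T>0$ there is a finite rank orthogonal projection $Q$ on $\Fock$ such that
\begin{align}
\|(1-Q)\psi\|\le\|\bar A_T\psi\|+\frac14\|\psi\|\label{CompactEq}
\end{align}
whenever $|P|\le E$ and $\psi\in\ran1(H(P)\le E)$.
\end{lemm}
{\it Proof.}
Let $\|\psi\|=1$. Let $\pi$ be the projection of $L^2(\R^3)$ onto the functions which vanish outside $D$ and are constant on the cubes of some generation $\Cu_{j_0}$.
We take $Q=\Gamma(\pi)1(N\le n_0)$.
By Lemma \ref{ALemma}, $a_D\psi=\bar A_T\psi+i\int_0^Tdt\,(1-t/T)J_t\psi$. Since $1-\Gamma(\pi)\le\dG(1-\pi)$, we obtain
\begin{align*}
\|(1-Q)\psi\|\le\|1(N>n_0)\psi\|+\|\dG(1-1_D)^{1/2}\psi\|+\|\bar A_T\psi\|+\int_0^Tdt\,\|(1-\pi)J_t\psi\|,
\end{align*}
where $\pi$ acts on the variable $k$ in the last term.
By Proposition \ref{Basic} (i), whose constants depend on $g$ but not on $D$, the sum of the first two terms is at most $1/8$ if $n_0$ and $L$ are large.

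Let $\Theta=1(H(P)\le E)$, and let $\chi$ be a continuous cutoff function, with $0\le\chi\le1$ and compact support, equal to $1$ near $0$.
By Proposition \ref{Basic} (iii), $k\mapsto H_k$ is continuous in norm resolvent sense, and $\|(1-\chi(H_k/r))\Theta\|\le Cr^{-1/2}$ for large $r$.
Both statements are uniform in $k\in D$ and $|P|\le E$.
Hence the functions $k\mapsto e^{itH_k}\Theta$, with $0\le t\le T$ and $|P|\le E$, are uniformly equicontinuous in norm on $D$.
As $v\in L^2(D)$, the last term is at most $1/8$ if $j_0$ is large. $\Box$

\begin{flushleft}
{\it Proof of Theorem \ref{Main}}
\end{flushleft}
By Proposition \ref{Fields}, we only have to show that $\Vac^{\pm}\cap\Hms^{\perp}=\{0\}$.
We treat the upper sign; for the lower one, reverse the order of all times.
Suppose that the intersection is nontrivial. It reduces $H$ and $\Pt$, so it contains a unit vector $\psi$ in the spectral subspace $\{H\le E,\ |\Pt|\le E\}$ for some $E>0$.
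Choose $L$ as in Lemma \ref{Compact}, and define
\begin{align}
F(s,t)=\int dP\,\la A_s\psi(P)|A_t\psi(P)\ra=\la\mathcal A_s\psi|1_D\mathcal A_t\psi\ra,
\end{align}
with $\mathcal A_t$ from (\ref{FullA}).
Since $\psi\in\Vac^+$, $\mathcal A_t\psi$ tends weakly to zero. Thus $F(s,t)\to0$ as $t\to\infty$, for each fixed $s$.
We integrate (\ref{KeyEq}) over $P$, with $t_1=0$, $t_2=s$ and $t_3=t$, and let $t_4\to\infty$. This gives
\begin{align}
|F(s,t)|\le|F(0,t)|+C_L(1+t-s)^{-\delta},\qquad0\le s\le t.
\end{align}
Let $\psi_s=e^{-isH}\psi$, and let $\bar A_T$ and $Q$ act fiberwise. Because $F(0,t)\to0$,
\begin{align}
\limsup_{s\to\infty}\|\bar A_T\psi_s\|^2=\limsup_{s\to\infty}\frac1{T^2}\int_0^Tdt\int_0^Tdt'\,F(s+t,s+t')\le\frac{2C_L}{1-\delta}\,T^{-\delta}.
\end{align}
We fix $T$ such that the right hand side is less than $1/16$, and take the corresponding $Q$.
By (\ref{CompactEq}), $\|(1-Q)\psi_s\|\le1/2$, that is, $\|Q\psi_s\|^2\ge3/4$, for all large $s$.

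On the other hand, $\psi(P)$ lies in the continuous subspace of $H(P)$ for almost every $P$, and $Q$ has finite rank.
By Wiener's theorem and dominated convergence, the time average of $\|Q\psi_s\|^2$ is zero.
This contradiction proves the theorem. $\Box$

\begin{flushleft}
{\it Proof of Corollary \ref{Spec}}
\end{flushleft}
(i) Let $\varphi\in\h$ with $\|\varphi(\cdot)\|$ bounded, and let $f\in C_0^{\infty}(\R^3)$.
The joint spectral measure of $(H+\omega(k),\Pt+k)$ in $\varphi\otimes f$ has the Fourier transform
\begin{align*}
\int dq\,e^{ix\cdot q}\la\varphi(q)|e^{itH(q)}\varphi(q)\ra\ \int dk\,|f(k)|^2e^{it\omega(k)+ik\cdot x}.
\end{align*}
The first factor is bounded in $L^2(dx)$ uniformly in $t$. By (\ref{DispEq}), the product belongs to $L^2(\R^4)$, so the measure is absolutely continuous.
Adding further bosons amounts to a convolution, which preserves this property.
By Theorem \ref{Main}, the joint spectrum of $(H,\Pt)$ on $\Hms^{\perp}$ is therefore absolutely continuous in $\R^4$.
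Applying this to the countably many vectors $P\mapsto e^{-P^2}(1-\Ppp(P))e_i$ and using Fubini's theorem, we obtain (i).

(ii) Choose $L$ as in Lemma \ref{Compact}.
If $H(P)\psi=\lambda\psi$, then $A_t\psi=e^{it(\hat H-\lambda)}a_D\psi$, and $\bar A_T\psi$ has the same norm limit for $T\to+\infty$ and $T\to-\infty$.
By linearity and Lemma \ref{ALemma}, this limit defines a bounded operator on $\ran\Ppp(P)1(H(P)\le E)$.
The vectors
\begin{align*}
P\mapsto1(|P|\le E)\,\Ppp(P)1(H(P)\le E)e_i
\end{align*}
belong to $\Vac^+$. Hence that operator vanishes for almost every $|P|\le E$.
For such $P$, let $\psi$ be a normalized eigenvector with eigenvalue at most $E$.
Averaging (\ref{KeyEq}) over $t_1\to-\infty$ and $t_4\to\infty$, we get $|\la A_s\psi|A_t\psi\ra|\le C_L(1+|t-s|)^{-\delta}$.
With $T$ and $Q$ chosen as in the preceding proof, it follows that $\|Q\psi\|^2\ge3/4$.
An orthonormal family of such vectors has at most $\frac43\dim\ran Q$ elements. $\Box$

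\appendix

\section{Nelson's bounds}\label{AppA}

We prove Theorem \ref{NelsonThm} and Proposition \ref{Basic}.
The argument is Nelson's \cite{Nelson}; see also \cite{GW}. We repeat it in order to keep track of $\omega$ and of the rate of convergence.

Let $\xi=\omega-\omega_0$, and note that $\omega_0/2\le\omega\le3\omega_0/2$. For a large $\Lambda_0$, put
\begin{align*}
G=-\frac{(1-\chi_{\Lambda_0})v}{\omega_0+k^2/2},\qquad U_{\Lambda}=W(G),\qquad\mathsf a=a(kG),\qquad\mathsf p=P-\Pf,
\end{align*}
and $T(P)=\frac12\mathsf p^2+\dG(\omega)$.
For $\Lambda<\infty$, the relations $U_{\Lambda}^*a(k)U_{\Lambda}=a(k)+G(k)$ and $a(k)\mathsf p=(\mathsf p-k)a(k)$ give $U_{\Lambda}^*H_{\Lambda}(P)U_{\Lambda}=T(P)+\mathsf B_{\Lambda}(P)$, where
\begin{align}
\mathsf B_{\Lambda}(P)={}&-\mathsf p\cdot\mathsf a-\mathsf a^*\cdot\mathsf p+\frac12(\mathsf a^2+\mathsf a^{*2})+\mathsf a^*\cdot\mathsf a\nonumber\\
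&+a(\chi_{\Lambda_0}v+\xi G)+a(\chi_{\Lambda_0}v+\xi G)^*+\la G|\xi G\ra-E_{\min\{\Lambda,\Lambda_0\}}.\label{Dressed}
\end{align}
We use the inequalities
\begin{align*}
\|a(f)\psi\|&\le\|\omega^{-1/2}f\|\,\|\dG(\omega)^{1/2}\psi\|,\\
\|(N+2)^{-1/2}a(f)a(f')\psi\|&\le\|\omega^{-1/4}f\|\,\|\omega^{-1/4}f'\|\,\|\dG(\omega)^{1/2}\psi\|.
\end{align*}
They follow from the Schwarz inequality and $\dG(\omega^{1/2})^2\le N\dG(\omega)$.
For $r\ge\Lambda_0$ we have, uniformly in $\Lambda\le\infty$ and for bounded $g$,
\begin{align*}
\|(1-\chi_r)\omega^{-1/4}kG\|+\|(1-\chi_r)\omega^{1/2}G\|\le Cr^{-1/4}.
\end{align*}
Since $N\le2\dG(\omega)/m$, (\ref{Dressed}) defines a quadratic form on $\D(T(P)^{1/2})$ also for $\Lambda=\infty$.
If $\Lambda_0$ is large enough, then, uniformly in $P$,
\begin{align}
\pm\mathsf B_{\Lambda}(P)&\le\frac12T(P)+C,\label{Form1}\\
\pm\big(\mathsf B_{\Lambda'}(P)-\mathsf B_{\Lambda}(P)\big)&\le C\Lambda^{-1/4}(T(P)+1),\qquad\Lambda_0\le\Lambda\le\Lambda'\le\infty.\label{Form2}
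\end{align}
We define $H_{\infty}(P)=U_{\infty}(T(P)+\mathsf B_{\infty}(P))U_{\infty}^*$ by the KLMN theorem.

Assertion (i) of Proposition \ref{Basic} follows from (\ref{Form1}) and $U_{\Lambda}^*\dG(\omega)U_{\Lambda}\le2\dG(\omega)+2\|\omega^{1/2}G\|^2$.
Assertion (ii) is trivial for $\Lambda\le\Lambda_0$. For $\Lambda\ge\Lambda_0$, it follows from (\ref{Form1}), (\ref{Form2}), the resolvent identity, and $\|(U_{\Lambda'}-U_{\Lambda})(N+1)^{-1/2}\|\le C\Lambda^{-1/4}$.
This also proves Theorem \ref{NelsonThm}.
Finally, $U_{\Lambda}$ and $\D(T(P)^{1/2})$ do not depend on $P$, and the transformed forms at $P'$ and $P$ differ by
\begin{align*}
(P'-P)\cdot(\mathsf p-\mathsf a-\mathsf a^*)+\frac12(P'-P)^2.
\end{align*}
Together with (\ref{Form1}), this gives (iii). $\Box$

\end{document}
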